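\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniquely ergodic Mather laminations]{Non-uniquely ergodic Mather laminations and splittings of the stable norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Finsler metrics on a closed oriented surface for which every ergodic length-minimizing measure has uniquely ergodic support. They are exactly the metrics whose stable norm is an $\ell^1$-sum of planar norms. Every other metric has uncountably many minimal minimizing laminations that are not uniquely ergodic.
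\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Length-minimizing geodesics on a two-dimensional torus are organized by their slope, and those of a given slope move like the orbits of a circle rotation. On a surface of higher genus the geodesics that minimize a homology class are still disjoint, but rotations give way to interval exchanges, which can be minimal without being uniquely ergodic \cite{keane}. Each homology class contains many laminations, however, and the metric decides which of them is shortest. It is natural to ask which metrics always choose uniquely ergodic ones.

The setting for this question is due to Mather \cite{mather}. A finite measure invariant under the geodesic flow of a surface $S$ has a class in $H_1(S;\R)$. The least mass of a measure in a class $x$ is the {\em stable norm} $\|x\|$, and a measure attaining it is {\em minimizing}. The support of an ergodic minimizing measure is a minimal geodesic lamination, which we call a {\em Mather lamination}.

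Massart \cite{massart} described the Mather laminations of rational classes, which are closed geodesics, and the shape of the unit ball near these classes. For irrational classes the main results concern generic systems. Ma\~n\'e \cite{mane} proved that in a class fixed in advance, a generic Lagrangian has a single minimizing measure, whose support is uniquely ergodic. Zhang \cite{zhang} treats a residual set of classes, and \cite{generic} obtains periodicity in a fixed class for $C^2$-generic potentials. For all classes at once, Bernard and Contreras \cite{bc} and Contreras and Miranda \cite{cm} bound the number of ergodic minimizing measures of a generic system, which leaves open whether two of them can share a support. In the other direction, one can build a metric around a prescribed lamination (see \cite{flm} for hyperbolic metrics), but this says nothing about a metric given in advance.

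A simple situation arises when $S$ consists of $g$ tori joined by long thin necks. A closed curve that crosses a neck does so in both directions, and surgery then shortens it without changing its homology class. So minimizers stay in the tori. We say that the stable norm of a surface of genus $g$ {\em splits} if $H_1(S;\R)$ is a direct sum of planes $P_1,\dots,P_g$ such that
$$\|x_1+\dots+x_g\|=\|x_1\|+\dots+\|x_g\|\qquad\text{for all } x_i\in P_i .$$
Our main result is that splitting is the only way to avoid non-unique ergodicity.

\begin{thm}\label{thm:main}
Let $S$ be a closed, connected, oriented surface of genus $g\geq 2$ with a Riemannian or Finsler metric.
\begin{enumerate}
\item If the stable norm splits, then every Mather lamination is uniquely ergodic.
\item If it does not split, then uncountably many Mather laminations carry exactly two ergodic probability measures.
\end{enumerate}
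\end{thm}

There is no hypothesis of genericity, curvature or reversibility. The theorem should be compared with the classical result in genus one, which goes back to Hedlund \cite{hedlund} and to Aubry--Mather theory.

\begin{thm}\textnormal{(see \cite{bangert,mather})}\label{thm:torus}
For every Riemannian metric on the two-dimensional torus, every Mather lamination is uniquely ergodic.
\end{thm}

Thus Theorem \ref{thm:torus} survives in higher genus precisely when the minimization problem decouples into $g$ problems of genus one. Both cases of Theorem \ref{thm:main} occur for hyperbolic metrics. The first occurs when $g$ handles are cut off by short geodesics, and symmetric surfaces give explicit examples of the second.

\begin{cor}\label{cor:examples}
Let $X$ be the Klein quartic, or the curve $y^2=x^n-1$ where $n$ has a prime factor at least $5$. The hyperbolic metric of $X$, and every Finsler metric sufficiently $C^0$-close to it, has uncountably many non-uniquely ergodic Mather laminations. Such curves exist in every genus $g\geq2$.
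\end{cor}

\begin{remark}
Gabai \cite[\S 9]{gabai} and Leininger, Lenzhen and Rafi \cite{llr} obtain non-uniquely ergodic laminations from disjoint curves by replacing them, one at a time, with much longer curves that are close to them as measures. We use the same alternation, in the form of a Baire category argument. Changing the splitting of a genus two surface infinitely often is also the mechanism of Cheung and Masur \cite{cheungmasur} for translation surfaces. The difficulty here is that we may choose only the homology class of each new curve, and the metric chooses the curve.
\end{remark}

\section{Background}

\begin{notation}
Throughout, $S$ is as in Theorem \ref{thm:main}. Finsler metrics are smooth and strongly convex off the zero section. Since they need not be reversible, a {\em norm} means a convex, positively homogeneous function that is positive away from $0$. We write $H=H_1(S;\R)$, and $\langle\,,\rangle$ for the intersection form, to which the symbol $\perp$ and the words {\em orthogonal} and {\em isotropic} refer. A subspace is {\em rational} if it is spanned by integral classes, and a cone or ray is rational if its span is. If $Y$ is a component of the complement of finitely many (possibly no) disjoint simple closed curves, $\widehat Y$ is the closed surface obtained by adding a point at each end of $Y$.
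\end{notation}

\subsection{Minimizing measures}

A {\em measure} is a finite positive Borel measure on the unit tangent bundle of $S$, invariant under the geodesic flow. We denote its mass by $|\mu|$. Its class $[\mu]\in H$ is defined by integrating closed $1$-forms. The function $\|x\|=\min\{|\mu|:[\mu]=x\}$ is a norm, and every closed curve has length at least the norm of its class. A {\em minimizing curve} is a primitive oriented closed geodesic whose length equals the norm of its class.

\head{Calibrations:}
Let $B^*$ be the compact set of $c\in H^1(S;\R)$ with $c\leq\|\cdot\|$. A {\em calibration} of $c\in B^*$ is a function $u$ on the universal abelian cover of $S$ such that
$$u(q)-u(p)\leq d(p,q)\quad\text{and}\quad u(kp)=u(p)+c(k)\ \text{ for } k\in H_1(S;\Z).$$
One example is $u(p)=\inf_k\,(c(k)+d(kp_0,p))$. Let $\Lambda_u$ be the set of unit vectors tangent to complete geodesics along whose lifts $u$ increases at unit rate. We use the following standard facts.

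\begin{enumerate}
\item[(C1)] The set $\Lambda_u$ is compact and invariant, and it projects injectively to an oriented geodesic lamination of $S$. Indeed, two of its geodesics meeting with different velocities would give a shortest path with a corner.
\item[(C2)] A measure $\mu$ is supported on $\Lambda_u$ if and only if $c([\mu])=|\mu|$, since the integral of the increase of $u$ in unit time is $c([\mu])$. Such a measure is minimizing, and every minimizing measure arises in this way.
\item[(C3)] Up to additive constants, any sequence of calibrations has a subsequence $u_n$ converging to a calibration $u$. Every limit of vectors $v_n\in\Lambda_{u_n}$ then lies in $\Lambda_u$.
\end{enumerate}

We identify subsets of $\Lambda_u$ with their projections. Let $J$ be a transverse arc that all leaves of $\Lambda_u$ cross in the same direction. A measure $\mu$ on $\Lambda_u$ induces a transverse measure $\bar\mu$ on $J$. If a leaf runs from $p\in J$ to $p'\in J$, and $\ell$ is the loop obtained by closing it up along $J$, then
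\begin{equation}\label{eq:flux}
\langle[\mu],[\ell]\rangle=\pm\,\bar\mu[p,p').
\end{equation}
By the ergodic theorem, any two measures on $\Lambda_u$ therefore have orthogonal classes. Note also that for $\bar\mu$-almost every $p$ we have $\bar\mu[p,p')>0$ for all $p'\neq p$.

\head{Faces:}
The following terms apply to any norm. Vectors $x_1,\dots,x_m$ are {\em compatible} if $\|\sum x_i\|=\sum\|x_i\|$. Equivalently, some linear functional bounded above by the norm agrees with it at every $x_i$. This is a closed condition, and it depends only on the rays of the $x_i$. A {\em face} is a convex cone $F\ni0$ on which the norm is linear, and which contains $x$ and $y$ whenever they are compatible and $x+y\in F$. So the faces are $\{0\}$ and the cones over the proper faces of the unit ball. We write $F(x)$ for the face with $x$ in its relative interior. A vector compatible with $x$ is compatible with all of $F(x)$. We call $x$, or its ray, {\em extreme} if $F(x)$ is a ray.

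By (C2), minimizing measures with compatible classes lie on a common $\Lambda_u$. Hence {\em the faces of the stable norm are isotropic}. Almost every ergodic component of a minimizing measure $\mu$ is minimizing, with class in $F([\mu])$. In particular every extreme class is the class of an ergodic minimizing measure.

\head{Closed leaves:}
The next lemma combines observations of Katok \cite{katok} and Massart \cite{massart}.

\begin{lem}\label{lem:closed}
Let $\nu,\nu'$ be mutually singular measures on $\Lambda_u$, supported in $Y$. If $[\nu]-[\nu']$ is an integral class of $\widehat Y$, then $\nu$-almost every leaf is closed.
\end{lem}

\begin{proof}
Otherwise the non-closed leaves have positive $\bar\nu$-measure on some transversal $J$. They carry no atoms. For $\bar\nu$-almost every $p$ on such a leaf, the leaf returns to $J$ at points $p_n\neq p$ with $p_n\to p$. Moreover $\bar\nu[p,p_n)$ is positive and tends to $0$, and $\bar\nu'[p,p_n)/\bar\nu[p,p_n)\to0$ by differentiation of measures on the line. By (\ref{eq:flux}), some loop then has non-integral intersection number with $[\nu]-[\nu']$, a contradiction.
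\end{proof}

\begin{lem}\label{lem:collar}
Let $u_n\to u$ be calibrations and let $\gamma$ be a closed leaf of $\Lambda_u$. Let $\mu_n$ be measures on $\Lambda_{u_n}$ with $\langle[\mu_n],[\gamma]\rangle=0$. There is an open neighborhood $N$ of $\gamma$ such that, for all large $n$, every leaf of $\supp\mu_n$ meeting $N$ is closed and homotopic to $\gamma$.
\end{lem}

\begin{proof}
By (C1) and (C3) we can choose open arcs $J_0\subset J$ transverse to $\gamma$, and a neighborhood $N$, with the following properties for large $n$. The leaves of $\Lambda_{u_n}$ cross $J$ in one direction, and those meeting $N$ cross $J_0$. The leaf through $p\in J_0$ follows $\gamma$ once and returns to $J$ at a point $p'$. The resulting loop is homotopic to $\gamma$, so $\bar\mu_n[p,p')=0$ by (\ref{eq:flux}). Thus $p'=p$ almost everywhere, and by continuity on all of $J_0\cap\supp\mu_n$.
\end{proof}

\begin{lem}\label{lem:minimal}
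Every Mather lamination is minimal.
\end{lem}

\begin{proof}
Let $\lambda$ be the support of an ergodic minimizing measure. If $\lambda$ contains a closed leaf, then it is a closed leaf, by Lemma \ref{lem:collar} and ergodicity. Suppose it contains none. By Mather's graph theorem \cite{mather} the tangent field of $\lambda$ is Lipschitz, so it extends to a flow on $S$. Maier's theorem \cite[Chapter 2]{abz} says that if one non-periodic recurrent orbit of a flow on a closed oriented surface lies in the closure of another, then they have the same closure. Apply it to a dense recurrent leaf of $\lambda$ and a leaf of a minimal subset of $\lambda$.
\end{proof}

\subsection{Rational faces}

The next two lemmas are essentially due to Massart \cite{massart}. We prove them in the form we need.

\begin{lem}\label{lem:rational}
The rational faces are the faces $F(h)$ with $h$ integral. For such a face $F$, the minimizing curves with class in $F$ are simple and disjoint, they fall into finitely many homotopy classes, and their union $\Gamma(F)$ is compact. Every minimizing measure with class in $F$ is supported on $\Gamma(F)$. In particular $F$ is the polyhedral cone generated by the classes of these curves.
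\end{lem}

\begin{proof}
A rational face has an integral class in its relative interior. Conversely let $F=F(h)$ with $h$ integral. The curves in question are leaves of one $\Lambda_u$, so they are simple and disjoint. Hence they have finitely many homotopy classes and lengths, which gives compactness. If $\mu$ is minimizing with class in $F$, then $nh-[\mu]\in F$ for some integer $n$. So $\mu$ is a summand of a minimizing measure of class $nh$. By Lemma \ref{lem:closed} with $\nu'=0$, almost all ergodic components of $\mu$ are closed leaves, and their classes lie in $F$.
\end{proof}

\begin{lem}\label{lem:cone}
Let $F=F(h)$ be a rational face with span $I$, and let $x\in I^\perp$. Then $F\subseteq F(x+nh)$ for all large $n$.
\end{lem}

\begin{proof}
Suppose this fails for infinitely many $n$. Let $\mu_n$ be a measure of class $h+x/n$ on some $\Lambda_{u_n}$. Passing to a subsequence, $u_n\to u$ and $\mu_n\to\mu$, where $\mu$ is a measure of class $h$ on $\Lambda_u$. By Lemma \ref{lem:rational}, $h$ is a non-negative combination of the classes of finitely many closed leaves $\gamma_j\subset\supp\mu$, and $[\gamma_j]\in I$. By Lemma \ref{lem:collar}, for large $n$ the closed leaves homotopic to $\gamma_j$ have positive $\mu_n$-measure. So $F(h+x/n)$ contains every $[\gamma_j]$, and hence contains $F$. This is a contradiction.
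\end{proof}

Taking $h$ and $x\notin I$ integral, we see that every rational face lies in one of dimension $g$. So there are rational faces of every dimension from $0$ to $g$.

\head{The reduced norm:}
The faces containing a rational face $F$ are described by a norm on a smaller space.

\begin{prop}\label{prop:reduced}
Let $F$ be a rational face with span $I$, and write $\bar x$ for the image of $x\in I^\perp$ in $I^\perp/I$. There are $c_F\in B^*$ and a norm $f$ on $I^\perp/I$ with the following properties.
\begin{enumerate}
\item $c_F(x)=\|x\|$ if and only if $x\in F$.
\item The classes $x$ compatible with $F$ lie in $I^\perp$, map onto $I^\perp/I$, and satisfy $f(\bar x)=\|x\|-c_F(x)$. If $c\in B^*$ agrees with the norm on $F$, then $c-c_F$ induces a functional on $I^\perp/I$ bounded above by $f$.
\item Let each of $x_1,\dots,x_m$ be compatible with $F$. Then $\bar x_1,\dots,\bar x_m$ are compatible if and only if $x_1,\dots,x_m$ and $F$ together are compatible.
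\item Projection is a bijection from the faces $F'\supseteq F$ to the faces of $f$. Moreover $F'$ consists of all classes compatible with $F$ whose image lies in the image of $F'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F=F(h)$ and $D(x)=\lim_n(\|x+nh\|-n\|h\|)$. This is the support function of the convex set $C=\{c\in B^*:c(h)=\|h\|\}$. We have $D(x)\leq\|x\|$, with equality exactly when $x$ is compatible with $F$. Such classes lie in $I^\perp$ by isotropy. By Lemma \ref{lem:cone}, if $x\in I^\perp$ then $x+nh$ is compatible with $F$ for large $n$, so the limit defining $D(x)$ is attained.

Choose $c_F$ in the relative interior of $C$. Suppose that $x\in I^\perp$ and $c_F(x)=D(x)$. Then $x$ is constant on $C$, so $D(x)+D(-x)=0$. For large $n$ the classes $nh+x$ and $nh-x$ are then compatible, so they lie in $F$, and $x\in I$. All elements of $C$ agree on $I$. Therefore $D-c_F$ descends to a norm $f$ on $I^\perp/I$, and (2) holds. If $c_F(x)=\|x\|$, then $x$ is compatible with $h$ and lies in $I$. Since $x+nh\in F$ for large $n$, we get $x\in F$. This proves (1).

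For (3), consider the inequalities
$$f\Big(\sum\bar x_i\Big)\leq\Big\|h+\sum x_i\Big\|-c_F\Big(h+\sum x_i\Big)\leq\sum f(\bar x_i).$$
The second is an equality exactly when $h,x_1,\dots,x_m$ are compatible, and then so is the first.

By (3), the classes compatible with $F$ that project into a given face of $f$ form a face containing $F$. Conversely let $x$ lie in a face $F'\supseteq F$. Suppose that $\bar x=\bar x_1+\bar x_2$, where $\bar x_1,\bar x_2$ are compatible and each $x_i$ is compatible with $F$. Then $x_1+x_2+y=x+y'$ for some $y,y'\in F$. The terms on the left are compatible by (3), so $x_1,x_2\in F'$. This proves (4).
\end{proof}

We call $f$ the {\em reduced norm} of $F$. A minimizing measure or curve is {\em $F$-minimizing} if its class is compatible with $F$.

\section{Edges of the reduced norm}\label{sec:edges}

In this section and the next, $G$ is a rational face of dimension $g-2$ with span $I$, and $f$ is its reduced norm on $V=I^\perp/I$. When $g=2$ we have $V=H$. The image of a class in $V$ is its {\em reduced class}. The integral classes give a unimodular symplectic lattice $V_\Z$ of rank four. A plane in $V$ is {\em unimodular} if it is spanned by $a,b\in V_\Z$ with $\langle a,b\rangle=1$.

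Let $\Sigma$ be the sphere of rays in $V$, with a round metric. The faces of $f$ are isotropic, so they have dimension at most two. An {\em edge} is an ordered pair $(x,y)$ of distinct compatible extreme rays, that is, the pair of boundary rays of a two-dimensional face. Every extreme ray contains the reduced class of an ergodic $G$-minimizing measure: take an extreme class, outside $G$, of the corresponding face of the stable norm.

A {\em curve class} is a non-zero reduced class of a $G$-minimizing curve. Disjoint simple closed curves with independent classes do not separate $S$, so they span a direct summand of $H_1(S;\Z)$. Apply this to $g-2$ curves of $\Gamma(G)$ together with one or two more. It shows that curve classes are primitive, and that two independent compatible curve classes form a basis of the lattice points in their plane.

By Lemma \ref{lem:rational}, the two rays of a rational face of dimension two are generated by curve classes $\alpha$ and $\beta$. By the previous paragraph, the only other possible curve class in this face is $\alpha+\beta$. We call the edge {\em tied} if $\alpha+\beta$ is a curve class, and {\em clean} if it is not. An edge is {\em tame} if it is clean or its face is not rational.

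\head{Lines:}
For the rest of this section fix an extreme curve class $\beta$, with ray $y$. Let $G'\supset G$ be the corresponding face of dimension $g-1$, with span $I'$ and reduced norm $f'$. Let
$$\pi:\beta^\perp\to W=\beta^\perp/\R\beta=I'^\perp/I'$$
be the projection. By isotropy the non-zero faces of $f'$ are rays. So by Proposition \ref{prop:reduced}(4), for each ray $s$ of $W$ there is exactly one edge $(x(s),y)$ with $\pi(x(s))=s$. Its face is rational exactly when $s$ is. We call this family of edges the {\em horizontal line} of $y$, and we call $s$ tied, clean or tame when its edge is.

Let $\Gamma_0$ consist of one curve from each homotopy class in $\Gamma(G')$. Their classes span $I'$, so one component $Y$ of $S\setminus\Gamma_0$ has genus one and the others are planar. Inclusion identifies $H_1(\widehat Y;\R)$ with $W$. Let $K$ be the closure of the union of the supports of the ergodic $G'$-minimizing measures whose class is not in $G'$.

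\begin{lem}\label{lem:K}
The compact set $K$ lies over $Y$ and is disjoint from $\Gamma(G')$.
\end{lem}

\begin{proof}
Let $\mu_n$ be measures as in the definition of $K$. Each lies on a lamination $\Lambda_{u_n}$ containing $\Gamma(G')$. If their supports accumulate on a leaf $\gamma$ of $\Gamma(G')$, then by (C3), Lemma \ref{lem:collar} and ergodicity some $\mu_n$ is carried by a closed leaf homotopic to $\gamma$. This contradicts $[\mu_n]\notin G'$. Each support is connected and its class is not in $I'$, so it does not lie in a planar component.
\end{proof}

\begin{lem}\label{lem:cont}
The map $s\mapsto x(s)$ is continuous at every tame $s$. If $s$ is tied, with curve classes $\alpha$ and $\alpha+\beta$, then the limit points of $x(s')$ as $s'\to s$ lie in the cone spanned by $\alpha$ and $\alpha+\beta$.
\end{lem}

\begin{proof}
Let $s_n\to s$, and let $\mu_n$ be an ergodic $G$-minimizing probability measure with reduced class on $x(s_n)$. It is $G'$-minimizing and supported on $K$, and so is any limit $\mu$ of the $\mu_n$. By Lemmas \ref{lem:rational} and \ref{lem:K}, no minimizing probability measure on $K$ has class in $G'$. So $\mu$, and almost all of its ergodic components, have non-zero image in $W$ lying on $s$.

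If $s$ is rational, these components are closed curves of reduced class $\alpha$ or $\alpha+\beta$, and the second does not occur when $s$ is clean. If $s$ is irrational, there is only one ergodic $G'$-minimizing probability measure over $s$. Indeed two such measures could be rescaled to be homologous in $\widehat Y$, and Lemma \ref{lem:closed} would make them closed curves. In each case the lemma follows.
\end{proof}

Tied edges are where the construction could break down, and the next lemma controls them. Let $\Theta$ be the set of linear functionals $\theta$ on $\beta^\perp$ that are integral on the lattice and have $\theta(\beta)=1$. Fix a Euclidean structure on $W$.

\begin{lem}\label{lem:sign}
Let $\theta\in\Theta$. There are no sequences $a_n,b_n$ of curve classes, each compatible with $\beta$, such that $\pi(a_n),\pi(b_n)$ form a basis of the lattice of $W$, the angle between them tends to $0$, and $\theta(a_n)\,\theta(b_n)<0$.
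\end{lem}

\begin{proof}
Suppose there are, and let $\gamma_n,\gamma_n'$ be $G'$-minimizing curves with reduced classes $a_n,b_n$. They lie in $K$. We may assume that $|\pi(a_n)|\geq|\pi(b_n)|$. Then $|\pi(a_n)|\to\infty$, and
$$\pi(b_n)=t_n\pi(a_n)+e_n\quad\text{with } t_n\geq0 \text{ and } e_n\to0 .$$

\medskip\noindent{\bf Step 1: a common limit lamination.}
Choose $c_n\in B^*$ agreeing with the norm on $G'$ and at $[\gamma_n]$, and a calibration $u_n$ of $c_n$. The functional $\xi_n$ on $W$ induced by $c_n-c_{G'}$ satisfies $\xi_n\leq f'$, with equality at $\pi(a_n)$. Therefore
$$\operatorname{length}(\gamma_n')-c_n([\gamma_n'])=(f'-\xi_n)(\pi(b_n))\leq f'(e_n)+f'(-e_n)\to0 .$$
Pass to a subsequence with $u_n\to u$, $c_n\to c$ and $\xi_n\to\xi$. Along a segment of bounded length of $\gamma_n$ or $\gamma_n'$, the increase of $u_n$ falls short of the length by $o(1)$. So every limit of tangent vectors of these curves lies in $K\cap\Lambda_u$.

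\medskip\noindent{\bf Step 2: heights.}
Identify the universal cover of the torus $\widehat Y$ with $W$, and regard $\xi$ as a height function on it. Every probability measure $\mu$ on $K\cap\Lambda_u$ satisfies $\xi([\mu])=1-c_{G'}([\mu])>0$, by Proposition \ref{prop:reduced}(1) and Lemma \ref{lem:K}. By compactness there is $T$ such that the height increases by more than $2$ along the lift of every orbit segment of length $T$ in $K\cap\Lambda_u$. For large $n$ it then increases by more than $1$ along the lift of every segment of length $T$ of $\gamma_n$ or $\gamma_n'$.

\medskip\noindent{\bf Step 3: a path dual to $\theta$.}
We claim that on closed curves in $Y$, the functional $\theta$ is the intersection number with a path $\delta$ in $\widehat Y$ whose endpoints are added points, possibly equal. By duality, $\theta$ is the intersection number with a relative cycle whose boundary records the values of $\theta$ on the boundary curves of $Y$. So it suffices to show that these values all vanish, except possibly for one $+1$ and one $-1$.

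The linear functionals on $I'$ correspond to the circulations on the graph dual to $\Gamma_0$. The circulation of $\theta$ equals $0$ on the curves with class in $G$ and $1$ on the others. The circulations vanishing on the former curves are the functionals on $I'/I$, so they form a line. Hence the support of $\theta$ is a single simple cycle. This cycle passes through the vertex $Y$ at most once, which proves the claim.

\medskip\noindent{\bf Step 4: conclusion.}
Fix a lift $\tilde\delta$ of $\delta$. The number $\theta(a_n)$ is the sum of the intersection numbers of $\tilde\delta$ with the lifts of $\gamma_n$, and similarly for $b_n$. So some lift of $\gamma_n$ and some lift of $\gamma_n'$ have intersection numbers of opposite signs with $\tilde\delta$. By Step 2 these lifts leave every compact set at a uniform rate. After passing to a subsequence they converge to lifts $\ell,\ell'$ of leaves of $K\cap\Lambda_u$. The limits avoid the endpoints of $\tilde\delta$, and they still have intersection numbers of opposite signs with it.

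Thus $\ell$ and $\ell'$ are distinct, and so disjoint by (C1). Each is a properly embedded line along which the height runs from $-\infty$ to $+\infty$. Hence the left side of one contains the left side of the other. But the signs say that one endpoint of $\tilde\delta$ is to the left of $\ell$ only, and the other is to the left of $\ell'$ only. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:line}
\begin{enumerate}
\item The clean rays are dense among the rays of $W$.
\item Let $P$ be a unimodular plane, and suppose that $x(s)\subset P$ for every clean $s$ in an open arc $A$. Then every $s$ in the closure of $A$ is tame and has $x(s)\subset P$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that every rational ray in some arc is tied. Choose a lattice basis $w_1,w_2$ of $W$ whose positive cone lies in this arc. On the two curve classes over a tied ray, any $\theta\in\Theta$ takes values $m$ and $m+1$. Call the ray positive if $m\geq0$ and negative otherwise. A positive ray has a curve class with $\theta>0$, and a negative ray has one with $\theta<0$. By adding to $\theta$ an integral functional on $W$, we make $w_1$ positive and $w_2$ negative. Replace by $w_1+w_2$ whichever of $w_1,w_2$ has the same sign as $w_1+w_2$, and repeat. The resulting sequence of bases contradicts Lemma \ref{lem:sign}.

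(2) By (1) we have $P\subset\beta^\perp$. Since $P$ is unimodular and $\beta$ is primitive, $P$ is the kernel of some $\theta\in\Theta$. By (1) and Lemma \ref{lem:cont}, $x(s)\subset P$ for every tame $s$ in the closure of $A$. If $s$ in the closure is tied, then $\theta$ vanishes on some ray of the cone spanned by $\alpha$ and $\alpha+\beta$. So its values on these two classes are $0$ and $\pm1$. In particular every rational ray of $A$ has a curve class over it with $\theta=0$.

Suppose that some $s$ in the closure is tied, and let $a$ be the curve class over it with $\theta(a)=\varepsilon=\pm1$. Complete $\pi(a)$ to a lattice basis by a vector $w$ such that $n\pi(a)+w$ points into $A$ for large $n$. Let $b_n$ be a curve class over this vector with $\theta(b_n)=0$. Let $\eta$ be the functional on $W$ with $\eta(\pi(a))=0$ and $\eta(w)=1$. Then $\theta-\varepsilon\,\eta\circ\pi\in\Theta$ equals $\varepsilon$ at $a$ and $-\varepsilon$ at $b_n$. This contradicts Lemma \ref{lem:sign}.
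\end{proof}

\section{Irreducible edges}

We keep $G$, $V$ and $f$. Exchanging coordinates, every rational extreme ray $x$ also has a {\em vertical line} of edges $(x,y(s))$. A line is {\em straight} at a parameter $s$ if its moving ray stays in a unimodular plane for all parameters near $s$. A {\em bend} is a tame edge that lies on a horizontal or vertical line which is not straight there.

For a plane $P$ we also write $P$ for its circle of rays in $\Sigma$. An edge $(x,y)$ is {\em reducible} if $x$ or $y$ is rational, or if $(x,y)\in P\times P^\perp$ for some unimodular plane $P$. Otherwise it is {\em irreducible}. Our goal is the following theorem.

\begin{thm}\label{thm:dichotomy}
Either there are uncountably many irreducible edges, or there is a unimodular plane $P$ such that $f(v+w)=f(v)+f(w)$ for all $v\in P$ and $w\in P^\perp$. In the second case every edge lies in $P\times P^\perp$ or $P^\perp\times P$, and no edge is tied.
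\end{thm}

A {\em sheet} is a product $J\times J'$ of non-empty connected open subsets of the circles $P$ and $P^\perp$, with $P$ unimodular, all of whose pairs are compatible.

\begin{lem}\label{lem:sheet}
Every pair in a sheet is a tame edge and is not a bend.
\end{lem}

\begin{proof}
For $x\in J$, the face $F(x)$ is compatible with every ray of $J'$. So it is orthogonal to $P^\perp$ and lies in $P$. Being isotropic, it is a ray. Thus the rays of $J$, and likewise those of $J'$, are extreme, and all pairs are edges. If $y\in J'$ is rational, then $J\times\{y\}$ is an open arc of the horizontal line of $y$. This arc is straight, and it is tame by Proposition \ref{prop:line}(2). The same holds for vertical lines.
\end{proof}

\begin{lem}\label{lem:finite}
Let $(x,y)$ be an edge, let $x_n\to x$ in $\Sigma$, and let $\epsilon>0$. Let $Q_n$ be unimodular planes containing $y$, such that every ray of $Q_n$ within $\epsilon$ of $y$ is compatible with $x_n$. Then there are only finitely many distinct $Q_n$.
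\end{lem}

\begin{proof}
Otherwise we may assume that the $Q_n$ are distinct and converge to a plane $Q$. Let $a_n,b_n$ be a lattice basis of $Q_n$ with $\langle a_n,b_n\rangle=1$. The integral bivectors $a_n\wedge b_n$ tend to infinity, so $Q$ is isotropic and $Q=Q^\perp$. Since $Q_n\perp x_n$, we get $x\subset Q$. Take non-zero vectors $v\in x$ and $w\in y$. For small $t>0$, the vector $w-tv\in Q$ is compatible with $v$. Then $w=(w-tv)+tv$ contradicts the extremality of $y$.
\end{proof}

Let $U,U'\subseteq\Sigma$ be open. A sheet $J\times J'$ {\em spans} the box $U\times U'$ if $J$ is a component of $U\cap P$ and $J'$ is a component of $U'\cap P^\perp$.

\begin{lem}\label{lem:box}
Suppose that $U\times U'$ contains no bend. Then every tame edge $(x,y)\in U\times U'$ with $x$ or $y$ rational lies in a sheet spanning $U\times U'$.
\end{lem}

\begin{proof}
Say $y$ is rational. Its horizontal line is straight at $(x,y)$, in some plane $P$. Let $J$ be the component of $x$ in $U\cap P$. We claim that $J\times\{y\}$ consists of tame edges of this line. The set of points of $J$ near which $J$ agrees with the line is open and non-empty, and it gives tame edges by Proposition \ref{prop:line}(2). By the same proposition, a limit point of this set in $J$ gives a tame edge of the line. This edge is in $U\times U'$, so the line is straight there, necessarily in the plane $P$. The claim follows by connectedness. Note that $y\subset P^\perp$.

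For each rational $x'\in J$, apply the claim to the vertical line through $(x',y)$. We get a unimodular plane $Q(x')$ containing $y$, such that the component of $y$ in $U'\cap Q(x')$ is compatible with $x'$. In particular $Q(x')\perp x'$. By Lemma \ref{lem:finite}, only finitely many planes $Q(x')$ occur over a compact subset of $J$. A plane other than $P^\perp$ is orthogonal to at most two rays of $P$. So $Q(x')=P^\perp$ for a dense set of $x'\in J$. Since compatibility is a closed condition, we obtain the required sheet.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Suppose that there are only countably many irreducible edges. We will show that there is no bend. Granting this, apply Lemma \ref{lem:box} with $U=U'=\Sigma$ to any clean edge. It shows that $P\times P^\perp$ is a sheet for some $P$, which is the asserted additivity. Additivity forces every extreme ray to lie in $P$ or $P^\perp$. The two rays of an edge are orthogonal, so one lies in each plane, and the edge is tame by Lemma \ref{lem:sheet}.

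Assume then that a bend exists. The extreme rays form a $G_\delta$ subset of $\Sigma$, so the edges form a $G_\delta$ subset of $\Sigma\times\Sigma$. Hence the closure $\mathcal Q$ of the set of bends, taken in the space of edges, is a non-empty Baire space. It is covered by countably many closed sets: the tori $P\times P^\perp$, the sets on which one coordinate equals a given rational ray, and the individual irreducible edges. One of these sets, $Z$, has interior in $\mathcal Q$. So there is a box $U\times U'$ containing a bend $e_0=(x_0,y_0)$, in which every bend belongs to $Z$. Bends are reducible, so $Z$ is of one of the first two kinds.

In each case we will find, after exchanging coordinates if necessary, edges $(x_n,y_0)\to e_0$ that lie in sheets spanning $U\times U'$. By Lemma \ref{lem:finite}, infinitely many of these sheets have the same planes, and then one of them contains $e_0$. This contradicts Lemma \ref{lem:sheet}.

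\medskip\noindent{\bf Case $Z=P\times P^\perp$:}
We may assume that the horizontal line is not straight at $e_0$. By Proposition \ref{prop:line}(2) and Lemma \ref{lem:cont}, there are clean edges $(x_n,y_0)\to e_0$ in $U\times U'$ with $x_n\notin P$. The box $(U\setminus P)\times U'$ contains no bend. So $(x_n,y_0)$ lies in a sheet $J\times J'$ spanning it, with planes $P_n\neq P$ and $P_n^\perp$. Let $J_n$ be the component of $x_n$ in $U\cap P_n$.

The rational rays $y\in J'\setminus P^\perp$ are dense in $J'$. For each of them, $(x_n,y)$ is a tame edge in the box $U\times(U'\setminus P^\perp)$, which also contains no bend. Lemma \ref{lem:box} gives a sheet through $(x_n,y)$ spanning this box. Its first plane is $P_n$, because the horizontal line of $y$ contains $J\times\{y\}$. So $J_n$ is compatible with $y$. By density, $J_n\times J'$ is a sheet, and it spans $U\times U'$.

\medskip\noindent{\bf Case $Z=\Sigma\times\{y_0\}$ with $y_0$ rational:}
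By Proposition \ref{prop:line}(1) and Lemma \ref{lem:cont}, there are clean edges $(x_n,y_0)\to e_0$ in $U\times U'$. Fix $n$, and let $(x_n,y(s))$ be the vertical line of $x_n$, with $y(s_0)=y_0$. It is continuous at $s_0$. So there is an arc $A$ about $s_0$ on which $y(s)$ stays in a compact subset of $U'$.

The box $U\times(U'\setminus\{y_0\})$ contains no bend. Choose a tame parameter in each component $A_\pm$ of $A\setminus\{s_0\}$. Lemma \ref{lem:box} gives sheets $J_\pm\times J_\pm'$ through the corresponding edges, spanning this box. The arc $J'_\pm$ is part of the vertical line, and it cannot end at a parameter in $A_\pm$, since its endpoint would then belong to $U'\setminus\{y_0\}$. So it covers all parameters in $A_\pm$, and $y_0$ is an endpoint of it.

The rays of $J_+$ and $J_-$ are therefore compatible with $y_0$, and they are extreme by Lemma \ref{lem:sheet}. Thus both sets are open arcs of the horizontal line of $y_0$, and both contain $x_n$. Hence they lie in the same plane, and $J_+=J_-$. It follows that $J_+\times(J_-'\cup\{y_0\}\cup J_+')$ is a sheet through $(x_n,y_0)$ spanning $U\times U'$.
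\end{proof}

\begin{prop}\label{prop:nue}
For every irreducible edge $(x,y)$ there is a Mather lamination that carries exactly two ergodic probability measures, with reduced classes on $x$ and $y$.
\end{prop}

\begin{proof}
Let $\mu,\nu$ be ergodic $G$-minimizing probability measures with reduced classes on $x,y$. They lie on a common $\Lambda_u$ with $\Gamma(G)$. Neither is a closed curve, because $x$ and $y$ are irrational. By Lemma \ref{lem:minimal}, their supports are disjoint from $\Gamma(G)$, and they are either equal or disjoint.

Suppose they are disjoint. Enclose them in disjoint connected subsurfaces $Y_1,Y_2$ that miss $\Gamma(G)$, and let $P_i$ be the image of $H_1(Y_i;\R)$ in $V$. The $P_i$ are rational and orthogonal, and each contains an irrational ray. So they are planes, and $P_2=P_1^\perp$. If $P_1$ were isotropic, then $P_1=P_2$, the face would be rational, and so would $x$ and $y$. Otherwise $Y_1$ has positive genus and contains two curves with intersection number one, so $P_1$ is unimodular. Both alternatives contradict irreducibility.

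Thus $\mu$ and $\nu$ have the same support $\lambda$. It lies in a component $Y$ of the complement of finitely many curves of $\Gamma(G)$ spanning $I$. The map $H_1(\widehat Y;\R)\to V$ preserves intersection numbers, so it is injective. Any third ergodic probability measure on $\lambda$ has reduced class in the face spanned by $x$ and $y$. So it is homologous in $\widehat Y$ to $a\mu+b\nu$ for some $a,b\geq0$. By Lemma \ref{lem:closed} it is then a closed leaf, which contradicts the minimality of $\lambda$.
\end{proof}

\section{Splitting of the stable norm}

It remains to assemble the splittings of the reduced norms.

\begin{thm}\label{thm:assemble}
Suppose that the second case of Theorem \ref{thm:dichotomy} holds for every rational face of dimension $g-2$. Then the stable norm splits.
\end{thm}

\begin{proof}
For $g=2$ there is nothing to prove, so let $g\geq3$. Let $F$ be a rational face of dimension $g$.

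First we show that the cone $F$ is simplicial. Let $G\subset F$ be a face of dimension $g-2$. The image of $F$ in the reduced space of $G$ is the face of a clean edge. Every extreme ray of $F$ contains the class of a minimizing curve, so it lies in one of the two facets of $F$ containing $G$. Now fix a facet $E$. An extreme ray outside $E$ lies in every other facet that meets $E$ in dimension $g-2$. The intersection of the spans of these facets meets the span of $E$ only in $0$, so it has dimension at most one. Thus each facet omits exactly one extreme ray, and $F$ is simplicial.

Let $a_1,\dots,a_g$ be the primitive integral extreme classes of $F$. Let $F_i$ be the facet omitting $a_i$, and let $G_{ij}=F_i\cap F_j$. For each rational ray in the reduced space of $F_i$, there is a unique rational face of dimension $g$ that contains $F_i$ and projects to this ray. This face is simplicial. We call a non-zero vector on its remaining extreme ray an {\em $i$-th apex} of $F$.

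The reduced norm of $G_{ij}$ is additive on two orthogonal planes $P_{ij}$ and $P_{ji}$, which contain the images of $a_i$ and $a_j$ respectively. The images of an $i$-th apex and of $a_j$ form an edge, so the former lies in $P_{ij}$. Define
$$P_i(F)=\{x\in F_i^\perp:\ \text{the image of } x \text{ lies in } P_{ij} \text{ for all } j\neq i\}.$$
The condition indexed by $j$ is one rational linear equation. It fails for $a_j$ and holds for $a_l$ when $l\neq i,j$. So $P_i(F)$ is a rational plane, complementary in $F_i^\perp$ to the span of $F_i$, and the $i$-th apexes are exactly the non-zero vectors on its rational rays. These planes are symplectic and mutually orthogonal, so their direct sum is $H$.

Let $F'$ be obtained from $F$ by replacing $a_j$ with a $j$-th apex $a_j'$. We claim that $P_i(F')=P_i(F)$ for all $i$. For $i=j$ this holds because $F_j'=F_j$. Let $i\neq j$, and let $x$ be an $i$-th apex of $F$. Each of $x$ and $a_j'$ is compatible with $G_{ij}$. Their images lie in $P_{ij}$ and $P_{ji}$, so they are compatible. By Proposition \ref{prop:reduced}(3), $x$ is compatible with the facet $F_i'$ spanned by $a_j'$ and $G_{ij}$. Since $x$ is extreme and is not in the span of $F_i'$, it is an $i$-th apex of $F'$. This proves the claim.

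Replacing the $a_i$ one at a time, we find that $x_1,\dots,x_g$ are compatible whenever each $x_i$ lies on a rational ray of $P_i(F)$. By continuity this holds for all $x_i\in P_i(F)$.
\end{proof}

\begin{lem}\label{lem:planes}
Suppose that the stable norm splits. Then the planes $P_i$ are symplectic and mutually orthogonal, their non-zero vectors are exactly the extreme classes, and each $P_i$ is spanned by classes of minimizing curves.
\end{lem}

\begin{proof}
Compatible classes are orthogonal, which gives the first assertion. If $0\neq x\in P_i$, then $F(x)$ is orthogonal to every other $P_j$. So it is an isotropic cone in $P_i$, that is, a ray. Conversely, by additivity an extreme class has only one non-zero component. By Lemma \ref{lem:rational}, every integral class is a non-negative combination of extreme classes of minimizing curves. Hence these classes span $H$, and those in $P_i$ span $P_i$.
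\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the stable norm does not split. By Theorems \ref{thm:assemble} and \ref{thm:dichotomy}, some rational face of dimension $g-2$ has uncountably many irreducible edges. Proposition \ref{prop:nue} gives a Mather lamination for each of them, and the lamination determines the edge up to order. This proves (2).

Now suppose that the norm splits. Let $\nu$ be an ergodic minimizing measure whose support $\lambda$ is not a closed curve. Write $[\nu]=\sum x_i$ with $x_i\in P_i$. For each non-zero $x_i$, let $\mu_i$ be an ergodic minimizing measure of class $x_i$. The $\mu_i$ lie on a common $\Lambda_u$ with $\nu$. By Lemma \ref{lem:closed}, $\nu$ is not singular to $\sum\mu_i$. So it is proportional to some $\mu_i$, and $[\nu]\in P_i$.

It follows that $[\nu]$ is compatible with the class of every minimizing curve in $P_j$, for $j\neq i$. By (C1) and minimality, $\lambda$ is disjoint from these curves. By Lemma \ref{lem:planes}, every measure on $\lambda$ then has class in $P_i$, and by isotropy these classes lie on one ray. Two distinct ergodic probability measures on $\lambda$ could be rescaled to be homologous, contradicting Lemma \ref{lem:closed}. This proves (1).
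\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Splitting passes to limits of norms: the planes converge along a subsequence, and additivity forces the limit planes to be independent. The stable norm depends continuously on the metric in the $C^0$ topology. So it suffices to show that the stable norm of $X$ does not split.

Each of these surfaces has an isometry $\phi$ whose action on $H$ has an eigenvalue $\zeta$ of prime order $p\geq5$ and does not have the eigenvalue $1$. For the Klein quartic, take an automorphism of order $7$, whose quotient is a sphere. For $y^2=x^n-1$, take $(x,y)\mapsto(e^{2\pi i/n}x,y)$. Its action on the forms $x^{j-1}dx/y$ shows that its eigenvalues on $H$ are the $n$-th roots of unity other than $\pm1$.

Suppose that the norm splits. By Lemma \ref{lem:planes} the planes are rational and $\phi$ permutes them. The eigenvalue $\zeta$ occurs in the sum of the planes of some orbit, of length $m$ say. Then $\zeta^m$ is an eigenvalue of $\phi^m$ on a rational plane $P$ of this orbit, so it has degree at most two over $\mathbb Q$. Since $p\geq5$, we get $\zeta^m=1$. If $0\neq v\in P$ is fixed by $\phi^m$, then $v+\phi v+\dots+\phi^{m-1}v$ is non-zero and fixed by $\phi$. This is a contradiction.

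Finally, the curve has genus $g$ for $n=2g+1$ and for $n=2g+2$. If neither number had a prime factor at least $5$, they would be a power of $3$ and a power of $2$. For $g\geq2$ this is impossible, because $3^k+1$ is never divisible by $8$.
\end{proof}

\begin{remark}
A Mather lamination in genus $g$ carries at most $g$ ergodic probability measures \cite{katok}, so the number two in Theorem \ref{thm:main} is optimal in genus two. In higher genus we do not determine which metrics have Mather laminations with more than two.
\end{remark}

\end{document}
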